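\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Splitting Counts of Homomorphisms:\\ the Asai--Yoshida Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent If $A$ and $G$ are finite groups and $A$ is abelian, then by a theorem of Yoshida the number of homomorphisms $A \to G$ is a multiple of $\gcd(|A|,|G|)$. In 1993 Asai and Yoshida conjectured that for arbitrary $A$ this number is a multiple of $\gcd(|A/A'|,|G|)$, where $A'$ is the commutator subgroup. We prove this conjecture, together with its companion for crossed homomorphisms, for every finitely generated group $A$. The proof splits the count along idempotents of the Burnside ring and shows that each piece has the required divisibility.
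\end{abstract}

\section{Introduction}

Let $G$ be a finite group and $n$ a positive integer. A theorem of Frobenius says that the number of solutions of $x^n=1$ in $G$ is a multiple of $\gcd(n,|G|)$. These solutions are the homomorphisms $\zz/n \to G$, so one can ask what happens when $\zz/n$ is replaced by another group $A$. Yoshida \cite{yos93} extended the theorem to finite abelian $A$. Asai and Yoshida \cite{ay93} then conjectured that
\begin{equation}\label{eq:conj}
|\Hom(A,G)| \equiv 0 \pmod{\gcd(|A/A'|,|G|)}
\end{equation}
for every finite group $A$. They reduced this to a second conjecture: if an abelian $p$-group $C$ acts on a $p$-group $H$, both finite, then the number of crossed homomorphisms $C \to H$ is a multiple of $\gcd(|C|,|H|)$.

Both problems ask for the number $s(\Gamma)$ of sections of a homomorphism $\Gamma \to A$ with finite kernel $H$. In the first $\Gamma$ is a direct product and in the second it is a semidirect product. Our main result, Theorem \ref{thm:main}, is the congruence
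$$s(\Gamma) \equiv 0 \pmod{\gcd(|A/A'|,|H|)}$$
for every finitely generated group $A$, where $\gcd(\infty,m)$ means $m$. Thus both conjectures are true (Corollary \ref{cor:ay}).

Our argument resembles the splitting method of Barnes \cite{barnes}. There the idempotents of the rational Burnside ring of a finite group cut the category of rational equivariant spectra into pieces, one for each conjugacy class of subgroups. We apply these idempotents to a count in place of a category, so no model categories will be needed, but we must control the denominators. The idempotent of the $p$-subgroups has denominator prime to $p$, and this reduces the problem to $p$-groups (Proposition \ref{prop:local}).

The idempotent of the elementary abelian subgroups of a given rank does the main work. Write $C=\Lambda/L$ with $\Lambda$ free abelian. We count the sections over $\Lambda$ whose restriction to $L$ is prescribed only modulo a normal subgroup $M$, and prove in Theorem \ref{thm:lattice} that their number is a multiple of $\gcd(|\Lambda:L|\,|M|,|H|)$. The extra parameter $M$ is what makes an induction possible. We evaluate the piece of the count cut out by the idempotent in two ways (Proposition \ref{prop:split}). Expanding by kernels gives the number we want, along with terms in which $\Lambda/L$ has larger exponent or smaller order. Expanding by images gives terms in which $H/M$ or $\Lambda/L$ is smaller.

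Section \ref{sec:app} contains the applications. Besides the two conjectures, we obtain a divisibility theorem for systems of equations with coefficients (Corollary \ref{cor:eq}) and a family of congruences for degrees of equivariant self-maps of the sphere (Corollary \ref{cor:deg}).

We should compare this with earlier work. The conjecture on crossed homomorphisms is a theorem of P.~Hall \cite{hall36} when $C$ is cyclic. The papers \cite{ay93,at99,at01,ant03} of Asai, Niwasaki, Takegahara and Yoshida establish it in several further cases. These include the case of abelian $H$, and the cases where $C$ is the product of a cyclic group with an elementary abelian group or with $\zz/p^2$. When $A/A'$ is infinite, \eqref{eq:conj} is due to Gordon and Rodriguez-Villegas \cite{grv12}, extending a theorem of Solomon \cite{sol69}. Brusyanskaya, Klyachko and Vasil'ev \cite{bkv19} prove a general theorem in which the exponent of $A/A'$ takes the place of its order. To our knowledge, even the case $C=\zz/p^3 \times \zz/p^3$ with arbitrary $H$ was not covered by previous results. None of these results is assumed below.

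\paragraph*{Acknowledgments}

Several ingredients are borrowed, although we include their proofs. Lemma \ref{lem:dress} goes back to Dress \cite{dress69}. Lemma \ref{lem:expand} is a variant of the idempotent formula of Gluck \cite{gluck81} and Yoshida \cite{yos83}, and of Hall's enumeration principle \cite{hall34}. Section \ref{sec:local} is a version of the reduction in \cite{ay93}. Lemma \ref{lem:rankone} is Hall's theorem \cite{hall36} for $p$-groups, proved in the manner of Brauer \cite{brauer69}.

\section{Burnside Rings}

We recall the idempotents of the rational Burnside ring and give formulas for the two that we need. Throughout, $p$ is a prime.

Let $B(G)$ be the Burnside ring of a finite group $G$. For $K \leqslant G$, the function $X \mapsto |X^K|$ on finite $G$-sets extends to a ring map $B(G) \otimes \qq \to \qq$, which we write as $x \mapsto x(K)$. Together these maps identify $B(G) \otimes \qq$ with a product of copies of $\qq$, indexed by the conjugacy classes of subgroups. So any collection of subgroups closed under conjugation has an idempotent, which takes the value $1$ on that collection and $0$ elsewhere.

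\begin{lem}\label{lem:dress}
The idempotent of the collection of $p$-subgroups of $G$ has the form $\sum_P c_P [G/P]$, where $P$ runs over $p$-subgroups and $c_P \in \zz_{(p)}$.
\end{lem}
\begin{proof}
Let $y=[G/S]$ for a Sylow $p$-subgroup $S$. If $Q$ is a $p$-subgroup then $y(Q) \equiv |G:S| \pmod p$, so $y(Q)$ is a unit of $\zz_{(p)}$. On every other subgroup $y$ vanishes. Hence the idempotent is $1-\prod_Q (1-y/y(Q))$, the product being over all $p$-subgroups. This is a $\zz_{(p)}$-linear combination of the $G$-sets $(G/S)^j$ with $j \geqslant 1$, and their stabilisers are $p$-groups.
\end{proof}

For an elementary abelian group $V$ of order $p^d$, put $\mu(V)=(-1)^d p^{\binom d2}$. We will use two facts about this number: $p^{\binom d2}$ is the order of a Sylow $p$-subgroup of $\Aut(V)$, and $\binom d2 \geqslant d-1$ for all $d \geqslant 0$.

\begin{lem}\label{lem:mobius}
For a finite elementary abelian $p$-group $U$, both $\sum_{V \leqslant U} \mu(V)$ and $\sum_{V \leqslant U} \mu(U/V)$ are equal to $1$ if $U$ is trivial and to $0$ otherwise.
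\end{lem}
\begin{proof}
Let $|U|=p^u$. The Gaussian coefficient $\binom ud_p$ counts the subgroups of order $p^d$, and also those of index $p^d$. Now set $t=-1$ in the identity $\sum_d p^{\binom d2} \binom ud_p t^d=\prod_{i=0}^{u-1}(1+p^i t)$.
\end{proof}

Let $H$ be a finite $p$-group. We write $\varepsilon_r \in B(H) \otimes \qq$ for the idempotent of the elementary abelian subgroups of order $p^r$. An \textbf{$r$-pair} in $H$ is a pair $(E,D)$ in which $E$ is such a subgroup and $D \leqslant E$.

\begin{lem}\label{lem:expand}
Let $H$ be a finite normal $p$-subgroup of a group $\Gamma$. Let $P \leqslant \Gamma$ have a $p$-group as its image in $\Aut(H)$, and let $T \leqslant H$ be centralised by $P$. Then
$$\varepsilon_r(T)=\sum \mu(E/D),$$
where the sum is over the $r$-pairs $(E,D)$ in $H$ with $T \leqslant D$ and $[P,E] \leqslant D$.
\end{lem}
\begin{proof}
Fix $E$ and let $D_0$ be generated by $T$ and $[P,E]$. The terms involving $E$ are those with $D_0 \leqslant D \leqslant E$. By Lemma \ref{lem:mobius} they add up to $1$ if $D_0=E$ and to $0$ otherwise. So it is enough to show that $D_0=E$ if and only if $T=E$.

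If $T=E$ then $[P,E]=1$ and $D_0=E$. Conversely, if $D_0=E$ then $P$ normalises $E$, we have $T \leqslant E$, and $[P,E/T]=E/T$. A $p$-group acting on a non-zero finite $\mathbb{F}_p$-vector space has non-zero coinvariants, so $T=E$.
\end{proof}

\section{Sections and Localisation}\label{sec:local}

In this section we set up the counting problem. We then show how to pass to a quotient of the base and how to replace the kernel by a $p$-group.

\begin{defn}
A \textbf{group over $A$} is a group $\Gamma$ with a homomorphism $\pi \colon \Gamma \to A$ whose kernel $H$ is finite. For $K \leqslant A$, a \textbf{section over $K$} is a homomorphism $\psi \colon K \to \Gamma$ such that $\pi\psi$ is the inclusion. A \textbf{section} is a section over $A$, and $s(\Gamma)$ is the number of sections.
\end{defn}

The base $A$ will always be finitely generated, so $s(\Gamma)$ is finite. We allow $\pi$ to be non-surjective, in which case $s(\Gamma)=0$. Thus every subgroup of $\Gamma$ is again a group over $A$.

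The kernel $H$ acts by conjugation on the sections over $K$, and the stabiliser of $\psi$ is the centraliser $C_H(\psi)$ of its image. We will often count one orbit at a time, using the equality
\begin{equation}\label{eq:gcd}
|H:H_1| \cdot \gcd(m,|H_1|)=\gcd(m\,|H:H_1|,|H|) \qquad (H_1 \leqslant H).
\end{equation}

\begin{lem}\label{lem:extend}
Let $A_0$ be a normal subgroup of $A$ and $\psi$ a section of $\Gamma$ over $A_0$. The sections of $\Gamma$ that extend $\psi$ are in bijection with the sections of a group over $A/A_0$ whose kernel is isomorphic to $C_H(\psi)$.
\end{lem}
\begin{proof}
Let $\Gamma_\psi$ be the subgroup of those $\gamma \in \Gamma$ for which
$$\gamma\, \psi(x)\, \gamma^{-1}=\psi\big(\pi(\gamma)\, x\, \pi(\gamma)^{-1}\big) \quad \text{for all } x \in A_0.$$
Any section that extends $\psi$ has its image in $\Gamma_\psi$. The subgroup $\psi(A_0)$ is normal in $\Gamma_\psi$, and $\Gamma_\psi \cap \pi^{-1}(A_0)=C_H(\psi) \times \psi(A_0)$. Hence $Q=\Gamma_\psi/\psi(A_0)$ is a group over $A/A_0$ with kernel $C_H(\psi)$.

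Since $\pi$ maps $\psi(A_0)$ isomorphically onto $A_0$, the natural map $\Gamma_\psi \to Q \times_{A/A_0} A$ is an isomorphism. It sends $\psi(x)$ to $(1,x)$. The sections of this fibre product which extend $x \mapsto (1,x)$ correspond to the sections of $Q$.
\end{proof}

\begin{prop}\label{prop:local}
Let $C$ be a finite abelian $p$-group and $\Gamma$ a group over $C$ with kernel $H$. Suppose that $\gcd(|C|,|H \cap P|)$ divides $s(P)$ for every $p$-subgroup $P$ of $\Gamma$. Then $\gcd(|C|,|H|)$ divides $s(\Gamma)$.
\end{prop}
\begin{proof}
Define a linear map $\sigma \colon B(\Gamma) \otimes \qq \to \qq$ by $\sigma(x)=\sum_\phi x(\phi(C))$, summing over all sections. Let $e=\sum_P c_P[\Gamma/P]$ be the idempotent of Lemma \ref{lem:dress}. It splits the count as $s(\Gamma)=\sigma(e)+\sigma(1-e)$, and the second term is zero because each $\phi(C)$ is a $p$-group.

A coset $\gamma P$ is fixed by $\phi(C)$ exactly when $\phi(C) \leqslant \gamma P \gamma^{-1}$. As $C$ is abelian, conjugation by $\gamma$ permutes the sections, so $\sigma([\Gamma/P])=|\Gamma:P|\,s(P)$. If $s(P) \neq 0$ then $P$ maps onto $C$ and $|\Gamma:P|=|H:H \cap P|$. Therefore
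$$s(\Gamma)=\sum_P c_P\, |H:H \cap P|\, s(P).$$
By \eqref{eq:gcd} each term lies in $\gcd(|C|,|H|)\,\zz_{(p)}$. This greatest common divisor is a power of $p$, so it divides the integer $s(\Gamma)$.
\end{proof}

\section{Saturated Sets}

We now introduce the sets of sections on which the induction runs. We treat the case of rank one and show how to discard a direct summand of the base.

In this section, and in the next up to the end of the proof of Theorem \ref{thm:lattice}, we use the following notation.
\begin{enumerate}
\item $\Lambda$ is a free abelian group of finite rank $r \geqslant 1$, written additively, and $L$ is a subgroup whose index is a power of $p$.
\item $\Gamma$ is a group over $\Lambda$ whose kernel $H$ is a finite $p$-group.
\item $M \leqslant H$ is a normal subgroup of $\Gamma$, and a bar denotes reduction modulo $M$.
\end{enumerate}
Thus $\bar\Gamma$ is a group over $\Lambda$ with kernel $\bar H$, and a section $\phi$ of $\Gamma$ gives a section $\bar\phi$ of $\bar\Gamma$.

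\begin{defn}
A set $\Phi$ of sections of $\Gamma$ is \textbf{$(L,M)$-saturated} if it is closed under conjugation by $H$ and contains every section that agrees on $L$, modulo $M$, with a member of $\Phi$. The pair $(\Lambda,L)$ is \textbf{good} if
$$|\Phi| \equiv 0 \pmod{\gcd(|\Lambda:L|\,|M|,|H|)}$$
for every $\Gamma$ and $M$ as above and every $(L,M)$-saturated set $\Phi$.
\end{defn}

\begin{lem}\label{lem:rankone}
If $\Lambda$ has rank one then $(\Lambda,L)$ is good.
\end{lem}
\begin{proof}
Take $\Lambda=\zz$ and $L=q\zz$, and identify sections with elements $g \in \pi^{-1}(1)$. A saturated set $\Phi$ is a union of cosets of $M$ and its image in $\bar\Gamma$ is $(L,1)$-saturated. Since $\gcd(q|M|,|H|)=|M|\gcd(q,|\bar H|)$, we may assume $M=1$.

Let $z$ be the $q$-th power of a member of $\Phi$. Then $\Phi$ contains the whole set $\Phi_z=\{g \in \pi^{-1}(1) : g^q=z\}$, which lies in $\Gamma_1=C_\Gamma(z)$. Put $H_1=C_H(z)$ and $p^t=\gcd(q,|H_1|)$. The group $\Gamma_1$ acts on $H_1$ through the finite $p$-group $\Gamma_1/\langle z \rangle$. So there are subgroups
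$$1=Y_0<Y_1<\dots<Y_t \leqslant H_1,$$
normal in $\Gamma_1$, with $Y_i/Y_{i-1}$ central of order $p$ in $\Gamma_1/Y_{i-1}$. If two elements of $\Gamma_1$ agree modulo $Y_i$, then their $p$-th powers agree modulo $Y_{i-1}$. As $p^t$ divides $q$, the set $\Phi_z$ is a union of cosets of $Y_t$.

The $H$-conjugates of $z$ therefore contribute $|H:H_1|\,|\Phi_z|$ elements to $\Phi$, and this is a multiple of $\gcd(q,|H|)$ by \eqref{eq:gcd}.
\end{proof}

\begin{lem}\label{lem:slice}
Suppose that $\Lambda=\Lambda_1 \oplus \Lambda_2$ and $L=L_1 \oplus L_2$ with $L_i \leqslant \Lambda_i$. If $\Lambda_2 \neq 0$ and $(\Lambda_2,L_2)$ is good, then $\gcd(|\Lambda_2:L_2|\,|M|,|H|)$ divides the size of every $(L,M)$-saturated set $\Phi$.
\end{lem}
\begin{proof}
Fix a section $\psi$ over $\Lambda_1$. Then $C_\Gamma(\psi) \cap \pi^{-1}(\Lambda_2)$ is a group over $\Lambda_2$, with kernel $H_1=C_H(\psi)$ and normal subgroup $M_1=M \cap H_1$. Restriction to $\Lambda_2$ is a bijection from the sections of $\Gamma$ extending $\psi$ to the sections of this group. It takes those lying in $\Phi$ to an $(L_2,M_1)$-saturated set.

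By the hypothesis and \eqref{eq:gcd}, the $H$-orbit of $\psi$ contributes to $|\Phi|$ a multiple of
$$\gcd(|\Lambda_2:L_2|\,|M_1|\,|H:H_1|,|H|).$$
Finally $|M:M_1| \leqslant |H:H_1|$ and both indices are powers of $p$, so $|M|$ divides $|M_1|\,|H:H_1|$.
\end{proof}

\section{The Splitting}

We first derive an identity between the sizes of saturated sets. We use it to prove that every pair $(\Lambda,L)$ is good, and then deduce the main result, Theorem \ref{thm:main}.

Call a section of $\bar\Gamma$ over a subgroup of $\Lambda$ \textbf{central} if its image lies in the centre of $\bar\Gamma$. Suppose that $J \leqslant \Lambda$ has index a power of $p$ and that $\chi$ is a central section of $\bar\Gamma$ over $J$. Each section $\phi$ of $\Gamma$ then gives a homomorphism
$$\theta_\phi \colon J \longrightarrow \bar H, \qquad \theta_\phi(x)=\bar\phi(x)\chi(x)^{-1},$$
whose image is centralised by $\bar\phi(\Lambda)$. Conjugating $\phi$ by $h \in H$ conjugates $\theta_\phi$ by $\bar h$. For a subgroup $K$ with $pJ \leqslant K \leqslant J$, and for an $r$-pair $(E,D)$ in $\bar H$, define sets of sections of $\Gamma$ by
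\begin{align*}
\Phi_K &= \{\phi : \theta_\phi(K)=1\},\\
\Phi_{E,D} &= \{\phi : \theta_\phi(J) \leqslant D \text{ and } [\bar\phi(\Lambda),E] \leqslant D\}.
\end{align*}

\begin{prop}\label{prop:split}
With this notation,
$$\sum_{pJ \leqslant K \leqslant J} \mu(K/pJ)\,|\Phi_K| \;=\; \sum_{(E,D)} \mu(E/D)\,|\Phi_{E,D}|,$$
where the second sum is over all $r$-pairs in $\bar H$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:mobius}, the left side is the number of sections $\phi$ with $\ker\theta_\phi=pJ$. The group $J$ is free abelian of rank $r$, so this condition holds exactly when $\theta_\phi(J)$ is elementary abelian of order $p^r$. Hence the left side is $\sum_\phi \varepsilon_r(\theta_\phi(J))$.

The group $\bar\Gamma$ acts on $\bar H$ through the finite $p$-group $\bar\Gamma/\chi(J)$. We can therefore apply Lemma \ref{lem:expand} with $P=\bar\phi(\Lambda)$ and $T=\theta_\phi(J)$. Summing over $\phi$ gives the right side.
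\end{proof}

\begin{thm}\label{thm:lattice}
The size of every $(L,M)$-saturated set of sections of $\Gamma$ is a multiple of $\gcd(|\Lambda:L|\,|M|,|H|)$.
\end{thm}
\begin{proof}
Suppose not. By a counterexample we mean data $\Lambda$, $L$, $\Gamma$, $M$, an $(L,M)$-saturated set $\Phi$ and an integer $n$, such that $p^n$ divides $|H|$ and $|\Lambda:L|\,|M|$ but does not divide $|\Phi|$. Given one, choose a basis $v_1,\dots,v_r$ of $\Lambda$ with
$$L=\bigoplus_{i=1}^r \zz\, p^{a_i} v_i, \qquad 0 \leqslant a_1 \leqslant \dots \leqslant a_r=b.$$
So $p^b$ is the exponent of $\Lambda/L$. Lemma \ref{lem:rankone} gives $r \geqslant 2$. The same lemma and Lemma \ref{lem:slice}, with $\Lambda_2=\zz v_r$, give $b<n$.

Choose a counterexample for which the triple $(r,|H:M|,n)$ is least in the lexicographic order. Subject to this, take $b$ as large as possible, which we can do since $b<n$. The theorem then holds for all data of smaller rank, and for all data of rank $r$ with a smaller value of $|H:M|$. In particular $a_1 \geqslant 1$, since otherwise Lemma \ref{lem:slice} with $\Lambda_1=\zz v_1$ would show that $p^n$ divides $|\Phi|$.

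\medskip\noindent
\emph{Step 1. Let $L \leqslant K \leqslant \Lambda$ with $|K:L| \leqslant p$. The number of $\phi \in \Phi$ for which $\bar\phi|_K$ is not central is a multiple of $p^n$.}

Let $\psi$ be a non-central section of $\bar\Gamma$ over $K$ that arises from a member of $\Phi$. By saturation, $\Phi$ contains the set $\Psi$ of all sections $\phi$ with $\bar\phi|_K=\psi$. Let $\Gamma_1$ be the preimage in $\Gamma$ of $C_{\bar\Gamma}(\psi)$ and put $H_1=H \cap \Gamma_1$, which contains $M$. The members of $\Psi$ take values in $\Gamma_1$, so $\Gamma_1$ maps onto $\Lambda$. As $\Gamma_1 \neq \Gamma$, it follows that $H_1 \neq H$.

Now $\Psi$ is a $(K,M)$-saturated set of sections of $\Gamma_1$ and $|H_1:M|<|H:M|$. Hence $\gcd(|\Lambda:K|\,|M|,|H_1|)$ divides $|\Psi|$. The $H$-orbit of $\psi$ contributes $|H:H_1|\,|\Psi|$ sections. Since $|K:L|$ divides $|H:H_1|$, this is a multiple of $p^n$ by \eqref{eq:gcd}.

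\medskip\noindent
\emph{Step 2. We may assume that there is a central section $\chi$ of $\bar\Gamma$ over
$$J=\bigoplus_{i<r} \zz\, p^{a_i-1} v_i \;\oplus\; \zz\, p^b v_r$$
such that $\Phi=\Phi_L$.}

By Step 1 with $K=L$, there is a central section $\chi$ over $L$ for which the number of $\phi \in \Phi$ with $\bar\phi|_L=\chi$ is not a multiple of $p^n$. These $\phi$ form an $(L,M)$-saturated set, namely the set of all sections with $\bar\phi|_L=\chi$. We replace $\Phi$ by this set.

For each $i<r$, apply Step 1 to the new $\Phi$ with $K=L+\zz\, p^{a_i-1}v_i$. Since $p^n$ does not divide $|\Phi|$, some $\phi_i \in \Phi$ has $\bar\phi_i|_K$ central. So $z_i=\bar\phi_i(p^{a_i-1}v_i)$ is a central element of $\bar\Gamma$ with $z_i^p=\chi(p^{a_i}v_i)$. Sending $p^{a_i-1}v_i$ to $z_i$ for $i<r$, and $p^bv_r$ to $\chi(p^bv_r)$, extends $\chi$ to a central section over $J$. This completes Step 2.

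\medskip
We now examine the two sides of Proposition \ref{prop:split} for this $J$ and $\chi$. Note that
$$L=pJ+\zz\, p^b v_r, \qquad |L:pJ|=p, \qquad |J:L|=p^{r-1}.$$

\medskip\noindent
\emph{Step 3. The left side is congruent to $-|\Phi|$ modulo $p^n$.}

The term $K=L$ is $-|\Phi|$. Take any other $K$ and write $|K:pJ|=p^d$. The set $\Phi_K$ is $(K,M)$-saturated and $|\Lambda:K|=p^{1-d}|\Lambda:L|$.

Suppose that $d \leqslant 1$. Then $p^n$ divides $|\Lambda:K|\,|M|$. Also $p^bv_r \notin K$, because $K$ contains $pJ$ and does not contain $L$. So the exponent of $\Lambda/K$ is greater than $p^b$, and $p^n$ divides $|\Phi_K|$ by the maximality of $b$.

Suppose that $d \geqslant 2$, and put $m=\max(n+1-d,0)$. Then $m<n$ and $p^m$ divides both $|H|$ and $|\Lambda:K|\,|M|$. By the minimality of $n$, it divides $|\Phi_K|$. As $p^{d-1}$ divides $\mu(K/pJ)$, this term is also a multiple of $p^n$.

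\medskip\noindent
\emph{Step 4. The right side is a multiple of $p^n$.}

We show this for each $H$-orbit of $r$-pairs separately. Fix $(E,D)$, write $|E:D|=p^k$ and let $N \leqslant H$ be the stabiliser of the pair. Up to sign, its orbit contributes
\begin{equation}\label{eq:orbit}
|H:N|\; p^{\binom k2}\, |\Phi_{E,D}|.
\end{equation}
Let $\Gamma_1$ consist of the $\gamma \in \Gamma$ with $[\bar\gamma,E] \leqslant D$. This is the subgroup of elements that normalise $E$ and $D$ and act trivially on $E/D$. Put $H_1=H \cap \Gamma_1$ and let $M_1$ be the preimage of $D$ in $H$. Since $E$ is abelian we have $M \leqslant M_1 \leqslant H_1$, and $M_1$ is normal in $\Gamma_1$. The set $\Phi_{E,D}$ is a $(J,M_1)$-saturated set of sections of $\Gamma_1$, and
$$|\Lambda:J|\,|M_1|=p^{1-r}|\Lambda:L| \cdot p^{r-k}|M|=p^{1-k}\,|\Lambda:L|\,|M|.$$

Suppose first that $|H_1:M_1|<|H:M|$. The theorem then applies to $\Phi_{E,D}$, so \eqref{eq:orbit} is a multiple of the greatest common divisor of
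$$p^{\binom k2+1-k}\,|\Lambda:L|\,|M| \qquad \text{and} \qquad |H:N|\, p^{\binom k2}\, |H_1|.$$
The first number is a multiple of $p^n$ because $\binom k2 \geqslant k-1$. The quotient $N/H_1$ embeds as a $p$-subgroup of $\Aut(E/D)$, so its order divides $p^{\binom k2}$. Hence the second number is a multiple of $|H|$, and so of $p^n$.

Otherwise $H_1=H$ and $M_1=M$, so that $D=1$ and $k=r \geqslant 2$. Put $m=\max(n+1-r,0)$. Then $m<n$ and $p^m$ divides both $|H|$ and $|\Lambda:J|\,|M|$, so it divides $|\Phi_{E,D}|$ by the minimality of $n$. Since $\binom r2 \geqslant r-1$, the number \eqref{eq:orbit} is again a multiple of $p^n$.

\medskip
Steps 3 and 4 and Proposition \ref{prop:split} show that $p^n$ divides $|\Phi|$, which is a contradiction.
\end{proof}

We now drop the standing assumptions on the base and the kernel.

\begin{thm}\label{thm:main}
Let $A$ be a finitely generated group and $\Gamma$ a group over $A$ with finite kernel $H$.
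\begin{enumerate}
\item The number of sections of $\Gamma$ is a multiple of $\gcd(|A/A'|,|H|)$.
\item Let $A_0$ be a subgroup of finite index in $A$ that contains $A'$, and let $\psi$ be a section over $A_0$. The number of sections of $\Gamma$ that extend $\psi$ is a multiple of $\gcd(|A:A_0|,|C_H(\psi)|)$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose first that $A$ is a finite abelian $p$-group and $H$ is a $p$-group. Write $A=\Lambda/L$ with $\Lambda$ free abelian of finite positive rank. The fibre product $\Gamma \times_A \Lambda$ is a group over $\Lambda$ with kernel $H$. The sections of $\Gamma$ correspond to those sections of the fibre product that send each $x \in L$ to $(1,x)$. These form an $(L,1)$-saturated set, so the first statement follows from Theorem \ref{thm:lattice}. By Proposition \ref{prop:local} it then holds for finite abelian $p$-groups $A$ and arbitrary $H$.

Now let $A$ be arbitrary and let $A/A_0$ be a quotient which is a finite abelian $p$-group. Lemma \ref{lem:extend} and the case just proved give the second statement for this $A_0$. Summing over the $H$-orbits of sections $\psi$ over $A_0$ and using \eqref{eq:gcd}, we see that $\gcd(|A:A_0|,|H|)$ divides $s(\Gamma)$. If $A/A'$ is finite we can take $|A:A_0|$ to be the $p$-part of its order. If it is infinite we can take $|A:A_0|$ to be any power of $p$. Since $p$ is arbitrary, the first statement follows.

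The second statement in general follows from Lemma \ref{lem:extend} and the first statement, applied to the base $A/A_0$.
\end{proof}

\section{Homomorphisms and Equations}\label{sec:app}

We specialise Theorem \ref{thm:main} to direct and semidirect products, which proves the two conjectures. We then apply it to equations over finite groups and finish by returning to the Burnside ring.

If $A$ acts on a group $H$, let $Z^1(A,H)$ be the set of crossed homomorphisms. These are the maps $f \colon A \to H$ with $f(xy)=f(x) \cdot {}^x\!f(y)$.

\begin{cor}\label{cor:ay}
Let $A$ be a finitely generated group.
\begin{enumerate}
\item For any action of $A$ on a finite group $H$, the number $|Z^1(A,H)|$ is a multiple of $\gcd(|A/A'|,|H|)$.
\item For any finite group $G$, the number $|\Hom(A,G)|$ is a multiple of $\gcd(|A/A'|,|G|)$.
\end{enumerate}
\end{cor}
\begin{proof}
The sections of $H \rtimes A \to A$ are the maps $x \mapsto (f(x),x)$ with $f \in Z^1(A,H)$. This gives the first statement, and the second is the case of the trivial action.
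\end{proof}

The modulus cannot be increased in general. If $A/A'$ is finite and $G$ is cyclic of order divisible by $|A/A'|$, there are exactly $|A/A'|$ homomorphisms.

Consider a finite system of equations $w_j(x_1,\dots,x_k)=1$ with coefficients in a finite group $G$. Its \textbf{exponent matrix} has as its $(j,i)$ entry the sum of the exponents of $x_i$ in $w_j$. Let $\Delta_i$ be the greatest common divisor of the $i \times i$ minors of this matrix, taken to be $0$ if there is no non-zero minor of that size. The result below is proved in \cite{bkv19} with the ratio $\Delta_k/\Delta_{k-1}$ in place of $\Delta_k$.

\begin{cor}\label{cor:eq}
Let $Z$ be the centraliser in $G$ of the coefficients of the system. The number of solutions in $G^k$ is a multiple of $\gcd(\Delta_k,|Z|)$.
\end{cor}
\begin{proof}
Let $G_0 \leqslant G$ be generated by the coefficients. Let $A$ be the quotient of the free product $G_0 * \langle x_1 \rangle * \dots * \langle x_k \rangle$ by the relations $w_j$. Solutions correspond to homomorphisms $A \to G$ whose composite with $G_0 \to A$ is the inclusion.

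The quotient of $A/A'$ by the image of $G_0$ is presented by the exponent matrix. It has order $\Delta_k$ if $\Delta_k \neq 0$ and is infinite otherwise. So there is a subgroup $A_0$, containing $A'$ and the image of $G_0$, whose index is $\Delta_k$ in the first case and $|Z|$ in the second.

Let $\psi$ be the restriction of a solution to $A_0$. Every extension of $\psi$ to $A$ is a solution. By the second part of Theorem \ref{thm:main} for $G \times A$, the number of extensions is a multiple of $\gcd(|A:A_0|,|C_G(\psi)|)$. The group $Z$ permutes these restrictions, and the stabiliser of $\psi$ is $C_G(\psi)$, which lies in $Z$. Summing over the orbits and using \eqref{eq:gcd} gives the result.
\end{proof}

For a finite group $G$, Segal's theorem \cite{segal} identifies $B(G)$ with the ring $[S,S]^G$ of self-maps of the equivariant sphere spectrum. If $x$ corresponds to $f$, then $x(K)$ is the degree of the fixed point map $f^K$. For $A=\zz$ the next statement is the classical congruence $\sum_{g \in G} \deg(f^{\langle g \rangle}) \equiv 0 \pmod{|G|}$.

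\begin{cor}\label{cor:deg}
For any finitely generated group $A$ and any $f \in [S,S]^G$,
$$\sum_{\phi \in \Hom(A,G)} \deg\big(f^{\phi(A)}\big) \equiv 0 \pmod{\gcd(|A/A'|,|G|)}.$$
\end{cor}
\begin{proof}
The sum is additive in $f$, so we may assume that $f$ corresponds to an orbit $G/K$. The sum is then $|G:K|\,|\Hom(A,K)|$. Now apply Corollary \ref{cor:ay} and \eqref{eq:gcd}.
\end{proof}

\end{document}
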